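\documentclass{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\kb}{\mathfrak{b}}
\newcommand{\kc}{\mathfrak{c}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\x}{\times}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\Ker}{Ker}

\title[Cancellation and rigidity for closed 4-manifolds]{Cancellation and rigidity for closed 4-manifolds\\ with abelian fundamental group}
\author{Claude}
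\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ and $Y$ be stably homeomorphic closed orientable topological 4-manifolds whose fundamental group is abelian of rank $n$.
By a theorem of Khan, they become homeomorphic after $n+2$ connected sums with $S^2\x S^2$.
Must the number of summands grow with $n$?

We show that it need not.
Six summands suffice for every abelian group, and a single summand suffices once $n\geqslant 33$.
The latter bound is sharp, and it equals the bound of Hambleton--Kreck for finite groups.

The last section dispenses with stabilization altogether.
For $n\geqslant 33$, two closed orientable 4-manifolds with fundamental group $\Z^n$ are homeomorphic if and only if they are homotopy equivalent and have the same Kirby--Siebenmann invariant.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed, connected, oriented topological 4-manifold with fundamental group $\pi$, and write
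\[
X_k := X \,\#\, k(S^2\x S^2).
\]
Call $Y$ \textbf{stably homeomorphic} to $X$ if $Y_k$ is homeomorphic to $X_k$ for some $k$.
Kreck \cite{Kreck} reduced this relation to bordism.
To classify manifolds up to homeomorphism, it remains to remove the added summands.

For finite $\pi$, Hambleton--Kreck \cite{HK} showed that $k=1$ is enough.
For infinite $\pi$, the known bounds grow with the dimension of the group ring.
Khan \cite{Khan} obtains $k=n+2$ when $\pi$ is virtually $\Z^n$, and Crowley--Sixt \cite{CrS} obtain a bound linear in the Hirsch length when $\pi$ is virtually polycyclic.
See \cite{Ham} and \cite[\S 6]{KNV} for further discussion of such bounds.
Among free abelian groups, complete unstable classifications are known for $\Z$ \cite{FQ} and $\Z^2$ \cite{HKT}.
For $\Z^n$ with $n\geqslant 5$, the surgery structure set of $X$ is infinite.

We prove that, for closed manifolds, abelian groups of large rank behave as well as finite groups do.
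One stabilization suffices in rank at least $33$, and six suffice in every rank (\ref{Cor_main}).
For $\Z^n$ with $n\geqslant 33$, the homotopy type and the Kirby--Siebenmann invariant determine the manifold (\ref{Cor_rigid}), just as in Freedman's theorem for the trivial group.

The proofs combine three facts.
First, the hyperbolic planes required by cancellation theorems only have to exist \emph{locally} on $\spec\Z[\pi]$, so they need not come from connected summands.
Second, away from the trivial character, the intersection form of a closed manifold locally contains $\frac12(\chi(X)-|\sign X|)$ hyperbolic planes.
Third, this number is automatically large: the cup product of $X$ yields an immersion of $\RP^{n-1}$, and projective spaces do not immerse in low codimension.
The whole problem is thereby concentrated at the trivial character.

\section{On cancellation independent of the rank}

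The main result (\ref{Thm_main}) of this section is a cancellation theorem whose hypotheses concern only the ordinary intersection form.
All 4-manifolds in the statements are closed, connected, oriented and topological.

\subsection{Statement of results}

Call $X$ \textbf{ample} if $\pi_1(X)$ is abelian of rank $n\geqslant 3$ and
\[
\chi(X)-|\sign X| \geqslant n+2 \qquad\text{and}\qquad \chi(X)\geqslant 2n+5 .
\]
Torsion in $\pi_1(X)$ is allowed.
If $X$ is ample, then so is each $X_k$.

\begin{thm}\label{Thm_main}
Suppose $X$ is ample, and suppose there are classes $u,w\in\pi_2(X)$ with integer intersection numbers
\[
u\cdot u=w\cdot w=0 \qquad\text{and}\qquad u\cdot w=1 .
\]
Then every manifold stably homeomorphic to $X$ is homeomorphic to $X$.
\end{thm}

For $\pi=\Z$, a criterion in terms of the ordinary intersection form is due to Hambleton--Teichner \cite{HT}.
In large rank, our numerical hypotheses are automatic.

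\begin{prop}\label{Prop_ample}
Suppose $\pi_1(X)$ is abelian of rank $n$.
If $n\geqslant 33$, then $X$ is ample.
If $n\geqslant 5$, then $X_6$ is ample.
\end{prop}

\begin{cor}\label{Cor_main}
Let $X$ and $Y$ be stably homeomorphic, with abelian fundamental group of rank $n$.
Then $X_6$ is homeomorphic to $Y_6$.
If $n\geqslant 33$, then $X\#(S^2\x S^2)$ is homeomorphic to $Y\#(S^2\x S^2)$.
\end{cor}

\begin{proof}
For $n\geqslant 5$, apply Theorem~\ref{Thm_main} to $X_6$, and for $n\geqslant 33$ apply it to $X_1$.
For $n\leqslant 4$, Khan's bound $n+2$ \cite[Corollary 2.4]{Khan} is at most six.
\end{proof}

Any stable classification now becomes an unstable one.
Here is the simplest case.

\begin{cor}\label{Cor_class}
Let $X$ and $Y$ have fundamental group $\Z^n$ with $n\geqslant 33$, and non-spin universal covers.
Suppose $X$ has classes $u,w$ as in Theorem~\ref{Thm_main}.
Then $X$ and $Y$ are homeomorphic if and only if, for some orientations, they have the same Euler characteristic, signature and Kirby--Siebenmann invariant, and isomorphic cup product forms $\bigwedge^4H^1\to\Z$.
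\end{cor}

\begin{proof}
By \cite{Kreck}, the stable type is determined by the Euler characteristic and the class in $\Omega_4^{\mathrm{STOP}}(T^n)=\Z\oplus\Z/2\oplus H_4(T^n)$, up to automorphisms of $\Z^n$.
Apply Proposition~\ref{Prop_ample} and Theorem~\ref{Thm_main}.
\end{proof}

\begin{rem}
The single summand in Corollary~\ref{Cor_main} cannot be omitted.
Let $Q$ be the boundary of an orientable 5-dimensional thickening of the 2-skeleton of $T^n$.
Spherical classes in $H_2(Q)$ die in the thickening, so their intersection numbers vanish.
Sum $Q$ with the simply connected manifolds whose forms are $E_8\oplus E_8$ and $D_{16}^+$.
The results are stably homeomorphic.
They are not homotopy equivalent, because the form on spherical classes, modulo its radical, recovers the definite lattice.
So the cancellation bound of \cite[Definition 6.5]{KNV} is exactly one for $\Z^n$ with $n\geqslant 33$.
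\end{rem}

Our proofs use both that $X$ is closed and that $\Z[\pi]$ is commutative.
We do not decide whether closed manifolds with \emph{virtually} abelian fundamental group admit a bound independent of the rank, and we do not claim that $6$ and $33$ are optimal.

\subsection{Definitions and lemmas}

Let $\pi$ be a finitely generated abelian group of rank $n\geqslant 3$.
The ring $A:=\Z[\pi]$ is reduced, noetherian and Jacobson, of dimension $n+1$.
It has the involution $\ol g=g^{-1}$ and the augmentation ideal $I$.
An element, ideal or subset of $\spec A$ is \textbf{invariant} if the involution preserves it.
We write $\cZ(\,\cdot\,)$ for zero sets in $\spec A$.
A set of negative dimension is empty.

For later use, note that for a prime $\kp$,
\begin{equation}\label{eqn:trace}
\kp\not\supseteq I \quad\Longrightarrow\quad c+\ol c\notin\kp \text{ for some } c\in A.
\end{equation}
Indeed, otherwise $\kp$ contains $2$ and each $g+g^{-1}$, hence each $(g-1)^2$.

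\begin{defn}
An \textbf{even module} is a finitely generated $A$-module $M$ with a hermitian form $\lambda$, linear in the first variable and possibly singular, such that each $\lambda(x,x)$ has the form $m+\ol m$.
A vector $x$ is \textbf{isotropic} if $\lambda(x,x)=0$, and \textbf{unimodular} if $\lambda(x,M)=A$.
The \textbf{hyperbolic plane} $H$ is free on isotropic vectors $e,f$ with $\lambda(e,f)=1$.
\end{defn}

In $\Z[\pi]$, the element $m+\ol m$ determines $m$ modulo $\{c-\ol c\}$.
So even modules are the quadratic modules of \cite{Bass,Khan}.
By expanding $\lambda(w,w)$, we see that for $w\in\kc M$ one can choose $m\in\kc\ol\kc$ with $m+\ol m=\lambda(w,w)$.

\begin{defn}[{cf.\ \cite[I:5.1]{Bass}}]
Suppose $u$ is isotropic, $\lambda(u,w)=0$, and $m+\ol m=\lambda(w,w)$.
The \textbf{transvection} $\sigma_{u,m,w}$ is the isometry
\[
x\longmapsto x+\lambda(x,u)\,w-\lambda(x,w)\,u-m\,\lambda(x,u)\,u .
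\]
We do not require $u$ to be unimodular.
For an invariant ideal $\kc$, the transvection has \textbf{level $\kc$} if $w\in\kc M$ and $m\in\kc$.
These generate a group $G(M,\kc)$, which acts trivially on $M/\kc M$.
\end{defn}

If $M=V\perp H$ and $w\in V$, then on the coordinates of $x=v+ae+bf$ we have
\begin{equation}\label{eqn:moves}
\begin{aligned}
\sigma_{e,m,w}&:\ (v,a,b)\longmapsto (v+bw,\ a-\lambda(v,w)-mb,\ b),\\
\sigma_{f,m,w}&:\ (v,a,b)\longmapsto (v+aw,\ a,\ b-\lambda(v,w)-ma).
\end{aligned}
\end{equation}

To move $x$ to $e$, it is enough to control the single coordinate $a=\lambda(x,f)$.

\begin{lem}\label{Lem_clear}
Let $x=v+ae+bf$ be isotropic, with $a\equiv 1$ modulo an invariant ideal $J$.
Then $\sigma_{f,-a\ol b,-v}(x)\in e+JM$.
If $x\in e+\kc M$, then this transvection has level $\kc$.
\end{lem}

\begin{proof}
Isotropy gives $\lambda(v,v)=-a\ol b-\ol ab$, so the transvection is defined.
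The image of $x$ is $(1-a)v+ae+\bigl(b(1-\ol a)+a\ol b(a-1)\bigr)f$.
\end{proof}

At the trivial character we use Eichler's classical argument.

\begin{lem}\label{Lem_aug}
Let $M=V\perp H$.
Suppose $u,w\in V$ satisfy $\lambda(u,u)\equiv\lambda(w,w)\equiv0$ and $\lambda(u,w)\equiv1$ modulo $I$.
If $\lambda(x,M)+I=A$, then for each $N$ there is a product $\gamma$ of transvections with $\lambda(\gamma x,f)\equiv 1$ modulo $I^N$.
\end{lem}

\begin{proof}
Reduce the matrix
\[
\begin{pmatrix} a&\lambda(v,w)\\ -\lambda(v,u)& b\end{pmatrix}
\]
modulo $I$.
The transvections \eqref{eqn:moves} with third parameter $\pm u$ or $\pm w$ perform all elementary row and column operations on this integer matrix.
So we can arrange that $a,b\in I$.
Then there is $z\in V$ with $\lambda(v,z)\equiv-1$ modulo $I$.
Write $\lambda(z,z)=m+\ol m$.
If $\eta:=a-1$ lies in $I^j$ with $j\geqslant0$, then $\sigma_{e,\eta\ol\eta m,-\ol\eta z}$ makes $a\equiv 1$ modulo $I^{j+1}$.
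It fixes $b$, and it fixes $v$ modulo $I$, so we can repeat.
\end{proof}

We turn to topology.
With its equivariant intersection form,
\[
K(X):=\Ker\bigl(w_2:\pi_2(X)\to\Z/2\bigr)
\]
is an even module, and $K(X_k)=K(X)\perp H^k$.
Write $e_i,f_i$ for the standard bases of the added planes.
An isometry $\gamma$ of $K(X_k)$ is \textbf{geometric} if, for some $j$, the isometry $\gamma\oplus 1$ of $K(X_{k+j})$ is induced by a based self-homeomorphism that is the identity on $\pi$.
The geometric isometries form a group.

\begin{lem}\label{Lem_geom}
The flips $e_i\leftrightarrow f_i$, the scalings $(e_i,f_i)\mapsto\pm g\,(e_i,f_i)$ with $g\in\pi$, and all transvections of $K(X_k)$ are geometric.
\end{lem}

\begin{proof}
Flips and signs come from symmetries of $S^2\x S^2$.
Scaling by $g$ comes from sliding the summand around a loop.
Each $\sigma_{e_i,m,w}$ with $w$ orthogonal to the $i$-th plane is geometric, by Cappell--Shaneson \cite[1.5]{CS}; see \cite[Lemma 2.8]{Khan} for the topological statement.
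By a flip, so is $\sigma_{f_i,m,w}$.

For a general $\sigma_{u,m,w}$, add one more plane $(e,f)$ and put $\tau:=\sigma_{f,0,u}$.
Then $\tau e=e+u$ and $\tau w=w$.
Direct substitution gives
\[
\tau\,\sigma_{e,m,w}\,\tau^{-1}=\sigma_{e+u,m,w}=\sigma_{e,0,\ol mu}\;\sigma_{u,m,w}\;\sigma_{e,m,w}.
\]
Hence $\sigma_{u,m,w}\oplus1$ is a product of transvections of the preceding kinds.
\end{proof}

The next lemma is the clutching construction of \cite{HK} and \cite[Lemma 2.13]{Khan}.

\begin{lem}\label{Lem_scob}
Suppose $Y$ is obtained from $X_k$ by surgery on disjoint framed 2-spheres, with classes $x_1,\dots,x_k$, whose complement has fundamental group $\pi$.
If a geometric isometry takes each $x_i$ to $e_i$, then $Y$ is homeomorphic to $X$.
\end{lem}

\begin{proof}
We may enlarge $k$, surgering each new summand along $S^2\x\mathrm{pt}$.
After applying a homeomorphism, we may then assume $x_i=e_i$.
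Attach 3-handles along these spheres to $(X\x[0,1])\,\natural\,k(S^2\x D^3)$.
Both ends of the resulting cobordism from $X$ to $Y$ induce isomorphisms on fundamental groups, and its handle complex is the identity map of $A^k$.
So it is an $s$-cobordism.
Abelian groups are good, so it is a product \cite[7.1A]{FQ}.
\end{proof}

The following condition replaces the global hyperbolic summand in Bass's cancellation theorem.

\begin{defn}\label{Def_wide}
An even module $V$ is \textbf{locally wide} if nonzerodivisors of $A$ act injectively on $V$, and for each prime $\kp\not\supseteq I$ there is an invariant nonzerodivisor $s\in I\setminus\kp$ with
\[
V[1/s]\;\cong\; V_0\perp H^r[1/s].
\]
Here $2r\geqslant n+2$, and $V_0$ is free and nonsingular over $A[1/s]$, of rank at least $n+2$.
\end{defn}

If $V$ is locally wide, then so is $V\perp H$.

\subsection{Proof of the main theorem}

The proof rests on one topological lemma and one algebraic theorem.
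Both are established in the next subsection.

\begin{lem}\label{Lem_wide}
If $X$ is ample, then $K(X)$ is locally wide.
\end{lem}

\begin{thm}\label{Thm_alg}
Let $V$ be locally wide, and let $M=V\perp H$.
For each $\kappa\geqslant 1$, there is $N\geqslant\kappa$ such that every unimodular isotropic vector in $e+I^NM$ is carried to $e$ by an element of $G(M,I^\kappa)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{Thm_main}]
The hypotheses pass from $X$ to each $X_k$.
By downward induction on $k$, it is enough to treat a homeomorphism $Y_1\to X_1$.

The image of $S^2\x\mathrm{pt}$ is a framed sphere with a geometric dual, and surgery on it yields $Y$.
Its class $x$ in $M:=K(X)\perp H$ is unimodular and isotropic.
By Lemma~\ref{Lem_wide}, Theorem~\ref{Thm_alg} applies; let $N$ be the exponent for $\kappa=1$.
The classes $u,w$ have even square, so they lie in $K(X)$.
Lemmas~\ref{Lem_aug} and~\ref{Lem_clear} move $x$ into $e+I^NM$ by transvections, and Theorem~\ref{Thm_alg} then moves it to $e$.
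Lemmas~\ref{Lem_geom} and~\ref{Lem_scob} finish the proof.
\end{proof}

\subsection{Remaining lemmas and proofs}

We begin with the local structure of the intersection form.

\begin{lem}\label{Lem_products}
For any finitely generated abelian group $\pi$, the group $H_4(\pi)$ is generated by the Pontryagin products $g\cdot z$ with $g\in\pi$ and $z\in H_3(\pi)$.
\end{lem}

\begin{proof}
Write $\pi=C\x\pi'$, where $C$ is infinite cyclic if $\pi$ is infinite, and otherwise is cyclic of order the exponent $q$ of $\pi$.
The K\"unneth formula has the terms
\[
H_4(\pi'),\quad H_1(C)\otimes H_3(\pi'),\quad H_3(C)\otimes H_1(\pi'),\quad \mathrm{Tor}(H_1C,H_2\pi').
\]
The first is handled by induction, and the next two consist of products.
The last vanishes if $C$ is infinite.
Otherwise $q$ annihilates $H_1\pi'$ and $H_2\pi'=\bigwedge^2\pi'$, so $\mathrm{Tor}(H_1C,H_i\pi')=H_i\pi'$ for $i=1,2$.
The K\"unneth sequence is natural for multiplication by $g\in\pi'$, and $\pi'\otimes H_1\pi'\to H_2\pi'$ is onto.
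So the products generate a subgroup mapping onto the last term.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem_wide}]
Since $n\geqslant3$, we have $H^i(\pi;A)=0$ for $i\leqslant2$.
By duality and universal coefficients, $\pi_2(X)$ embeds in its dual, and $H_i(X;A)=0$ for $i\neq0,2$.
In particular, nonzerodivisors act injectively on $K(X)$.

Fix $\kp\not\supseteq I$.
Let $B$ be obtained from $A$ by inverting all invariant nonzerodivisors outside $\kp$.
If $y$ avoids $\kp$, $\ol\kp$ and the minimal primes, then $y\ol y$ has been inverted.
So $B$ is semilocal.

The subgroup $\pi_\kp:=\{g\mid g-1\in\kp\}$ of $\pi$ is proper.
Let $\Sigma$ be the set of elements of infinite order outside $\pi_\kp$.
It is nonempty, since elements of infinite order generate $\pi$.
It also generates $\pi$: if $g\in\Sigma$ and $h\in\pi$, then one of $hg,hg^2,hg^3,hg^4$ lies in $\Sigma$.
For $g\in\Sigma$, the element $1-g$ is a unit of $B$.
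Hence $IB=B$.
By \eqref{eqn:trace}, the ideal $\{c+\ol c\}$ of the invariant subring of $B$ lies in no maximal ideal, so $c+\ol c=1$ for some $c\in B$.

As $IB=B$, the homology of $C_*(X;B)$ is concentrated in degree two, where it equals $K(X)\otimes B$.
By duality, its cohomology is concentrated there too.
So $K(X)\otimes B$ is stably free, hence free, of rank $\chi(X)$, and its form is nonsingular.

When $1=c+\ol c$, the free symmetric $L$-group $L^4(B)$ equals the quadratic one, which is the Witt group of nonsingular forms on free modules \cite[3.3, 4.3, 5.1]{Ranicki}.
The Witt class of $K(X)\otimes B$ is therefore the symmetric signature of $X$ over $B$.
It depends only on the bordism class
\[
[X]\in\Omega_4^{\mathrm{STOP}}(B\pi)=\Omega_4^{\mathrm{STOP}}\oplus H_4(\pi).
\]
By Lemma~\ref{Lem_products}, $X$ is bordant to the disjoint union of a simply connected manifold of the same signature and products $S^1\x P^3$ whose circles represent elements $g\in\Sigma$.
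These products are acyclic over $B$, since $1-g$ is a unit.
So $K(X)\otimes B$ is stably isometric to
\[
|\sign X|\,\langle\pm1\rangle\perp (H\otimes B)^{r_0},\qquad 2r_0=\chi(X)-|\sign X| .
\]
Over a semilocal ring, a hyperbolic plane can be cancelled from a form containing two of them \cite[IV:3.5, with $d=0$]{Bass}.
Since $r_0\geqslant1$, the two forms are isometric.

Put $r:=\lfloor (n+3)/2\rfloor$.
Ampleness gives $r\leqslant r_0$ and $\chi(X)-2r\geqslant n+2$.
Finally, the isometry is defined over some $A[1/s]$.
Multiplying $s$ by $(1-g)(1-g^{-1})$ with $g\in\Sigma$ puts it in $I$.
\end{proof}

Next comes general position, in the style of Bass \cite{Bass} and Eisenbud--Evans \cite{EE}.
Fix an invariant element $t\in I$ and an invariant locally closed set $U\subseteq\spec A$ disjoint from $\cZ(t)$.
A \textbf{point} will mean a maximal ideal; each nonempty locally closed set contains one.
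A \textbf{pair} is a set $\{\km,\ol\km\}$ of points, possibly with $\km=\ol\km$.
A vector of a free module \textbf{vanishes} at a prime if its coordinates do.
The fixed locus of the involution,
\[
F:=\cZ(c-\ol c\mid c\in A)=\spec\Z[\pi/2\pi],
\]
has dimension one.
The next lemma says that, away from $F$, one hyperbolic plane lowers dimension by two.

\begin{lem}\label{Lem_step}
Let $L$ be a free even module of rank at least $n+2$, nonsingular over $A[1/t]$.
Suppose $x=v+ae+bf\in L\perp H$ vanishes nowhere on $U$.
\begin{enumerate}
\item After applying an element of $G(L\perp H,tA)$, the vector $v$ vanishes nowhere on $U$.
\item Suppose also that $L$ contains a hyperbolic plane, and that $T\subseteq U$ is closed and invariant.
Then we can arrange in addition that $T':=T\cap\cZ(a,\ol a)$ satisfies
\[
\dim(T'\setminus F)\leqslant\dim(T\setminus F)-2,\qquad \dim(T'\cap F)\leqslant\dim(T\cap F)-1 .
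\]
\end{enumerate}
\end{lem}

\begin{proof}
Call the transvections \eqref{eqn:moves} \textbf{$e$-moves} and \textbf{$f$-moves}.
Everything proved about $e$-moves holds for $f$-moves with $a$ and $b$ exchanged.
We first prove an interpolation statement.

\smallskip
$(*)$ \emph{Suppose $v$ and $b$ have no common zero on $U$.
For each of finitely many pairs in $U$, let an $e$-move be given after which $v$ is nonzero on that pair.
Then there is one $e$-move of level $tA$ that agrees with each given move on its pair, and after which $v$ vanishes nowhere on $U$.}
\smallskip

Let $(m_i,w_i)$ be the given parameters.
Choose $c_i\in tA$ equal to $1$ on the $i$-th pair and to $0$ on the others.
Put
\[
w':=\sum_i c_iw_i,\qquad m':=\sum_i c_i\ol c_im_i+\sum_{i<j}c_i\ol c_j\lambda(w_i,w_j).
\]
Let $\kc$ be the product of $tA$ and all points of the pairs.
We choose $w''\in\kc L$ one coordinate at a time, so that the common zero set in $U\setminus\cZ(b\kc)$ of the first $j$ coordinates of $v+bw'+bw''$ has dimension at most $n+1-j$.
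To pass from $j$ to $j+1$, pick a point on each component of this set, and make the next coordinate nonzero there by the Chinese remainder theorem.
For $j=n+2$ the set is empty.
On $U\cap\cZ(b\kc)$, the new vector is nonzero by hypothesis.
Choose $m''\in\kc$ with $m''+\ol{m''}=\lambda(w'',w'')$.
The parameters $w'+w''$ and $m'+\lambda(w',w'')+m''$ prove $(*)$.

For (1), the same choice of coordinates gives an $f$-move of level $tA$ after which $v$ has no zero on $U\setminus\cZ(a)$.
At a common zero of $a$ and $v$, this move does not change $b$, which is nonzero there.
Now apply $(*)$ with no pairs.

For (2), assume (1) has been done.
Let $e_0,f_0$ span a hyperbolic plane in $L$, and put
\[
\nu:=a\ol b+\ol ab=\lambda(x,x)-\lambda(v,v).
\]
We claim that, at any point $\km\in U$, each of the following can be achieved by an $e$-move that leaves $v$ nonzero on $\{\km,\ol\km\}$:
\[
\text{(i) } a\notin\km; \qquad\qquad \text{(ii) } \nu\notin\km, \text{ provided that } b\notin\km .
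\]

For (i), we may assume $a\in\km$.
Suppose $\km=\ol\km$.
The module $L$ is spanned by isotropic vectors, namely $e_0$, $f_0$, and $e_0+z-mf_0$ for $z\perp e_0,f_0$ with $m+\ol m=\lambda(z,z)$.
Choose an isotropic $w$ with $\lambda(v,w)\notin\km$, and use $\sigma_{e,0,w}$.
The new $v$ is nonzero at $\km$, because $\lambda(v+bw,w)=\lambda(v,w)$.
Suppose instead $\km\neq\ol\km$.
Take $w\in\km L$ and $m\in\km$.
The residue of $w$ modulo $\ol\km$ is arbitrary.
The condition $\lambda(v,w)\notin\km$ excludes a hyperplane of residues, and the condition that $v+bw$ be nonzero at $\ol\km$ excludes at most one more residue.
So a choice exists.

For (ii), the new $v$ can be given any residue modulo $\km$.
If $\km=\ol\km$, take $c$ as in \eqref{eqn:trace}.
The vectors $e_0$ and $e_0+cf_0$ have different squares modulo $\km$, so one of them will do.
If $\km\neq\ol\km$, take $w\in\ol\km L$.
Modulo $\km$, the new square $\lambda(v,v)$ is then a nonzero linear function of the new residue.
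We need only avoid an affine hyperplane and the origin.
This proves the claim.

Write $T^\circ:=T\setminus F$ and $d:=\dim T^\circ$.
Pick a point on each component of $T^\circ$ and of $T\cap F$, and let $S_1$ be the resulting set of pairs.
By (i) for $f$-moves and by $(*)$, make $b$ nonzero at one point of each pair in $S_1$.
Then $T^\circ\cap\cZ(b,\ol b)$ has dimension at most $d-1$.
Pick a point on each of its components, obtaining a set $S_2$ of pairs disjoint from $S_1$.
By (i), (ii) and $(*)$, a single $e$-move makes $\nu$ nonzero on each pair in $S_1$, and $a$ nonzero at one point of each pair in $S_2$.
It does not change $b$.
Now $v$ vanishes nowhere on $U$, and
\begin{gather*}
\dim \bigl(T\cap F\cap\cZ(\nu)\bigr)\leqslant\dim(T\cap F)-1,\\
\dim \bigl(T^\circ\cap\cZ(\nu)\bigr)\leqslant d-1,\qquad
\dim \bigl(T^\circ\cap\cZ(a,\ol a,b,\ol b)\bigr)\leqslant d-2 .
\end{gather*}

On each $(d-1)$-dimensional component of $T^\circ\cap\cZ(\nu)$, pick a point where one of $a,\ol a,b,\ol b$ is nonzero.
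Choose $z\in tA$ with $\ol z=-z$ that is nonzero on those resulting pairs where $a$ vanishes at both points, and zero on the other resulting pairs.
Since the pairs avoid $F$, a sum of elements $y\ol y(c-\ol c)$ does this.
The move $\sigma_{e,z,0}$ replaces $a$ by $a-zb$, and fixes $v$, $b$ and $\nu$.
Afterwards, none of the points just picked lies in $\cZ(a,\ol a)$.
Since $\cZ(a,\ol a)\subseteq\cZ(\nu)$, both inequalities follow.
\end{proof}

\begin{lem}\label{Lem_rel}
Let $M'=L\perp H^r\perp H$, with $L$ as in Lemma~\ref{Lem_step} and $2r\geqslant n+2$.
Let $J$ be an invariant ideal.
Suppose $x\in e+tM'$ vanishes nowhere on $U:=\cZ(J)\setminus\cZ(t)$.
Then $\lambda(\gamma x,f)\equiv1$ modulo $J$ for some $\gamma\in G(M',tA)$.
\end{lem}

\begin{proof}
Let $e_i',f_i'$ be the standard bases in $H^r$.
Use instead the hyperbolic basis
\[
e_0=e-e_1',\quad f_0=f,\qquad e_1=e_1',\quad f_1=f_1'+f,\qquad e_i=e_i',\quad f_i=f_i'\quad(i\geqslant2).
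\]
Write $x=v+\sum_{i=0}^r(a_ie_i+b_if_i)$ with $v\in L$.
Then $a_0=\lambda(x,f)$.
As $e=e_0+e_1$, we have $a_0\equiv a_1\equiv1$ modulo $t$, and this persists under $G(M',tA)$.

Apply Lemma~\ref{Lem_step}(2) to the planes $1,\dots,r$ in turn, starting with $T=U$.
Each step takes place in the orthogonal complement of the planes already used, where the component of $x$ vanishes nowhere on $U$.
So it leaves the earlier $a_i$ unchanged.
Since $2r>n+1$ and $r>1=\dim F$, we arrive at
\[
U\cap\cZ(a_1,\ol a_1,\dots,a_r,\ol a_r)=\varnothing .
\]
By Lemma~\ref{Lem_step}(1) for the plane $0$, we may also assume that $v$ vanishes nowhere on $U$.

Put $\kb:=J+(a_1,\dots,a_r)$.
Since $a_1\equiv1$ modulo $t$, we have $\cZ(\kb)\subseteq U$.
Hence $\kb$ is comaximal with each of $tA$, $\ol\kb$ and $\lambda(v,L)$.
Choose $w\in tL$ with $\lambda(v,w)\equiv a_0-1$ modulo $\kb$, and $m\in tA$ with $m+\ol m=\lambda(w,w)$.
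Choose $y\in\kb$ with $\ol y\equiv1$ modulo $\kb$.
Replacing $m$ by $m-\ol ym+y\ol m$, we get $m\in\kb$ as well.
After applying $\sigma_{e_0,m,w}$, we have
\[
a_0-1\in\kb\cap tA=t\kb .
\]
So $a_0-1\equiv\sum_{i\geqslant1}tc_ia_i$ modulo $J$, for some $c_i\in A$.
Now apply $\sigma_{e_0,0,w'}$ with $w':=\sum_{i\geqslant1}t\,\ol c_if_i$.
\end{proof}

We globalize by clearing denominators.
This device goes back to Quillen and Suslin, and its combination with completion to Bak \cite{Bak}.

\begin{proof}[Proof of Theorem \ref{Thm_alg}]
Write $G:=G(M,I^\kappa)$.
We prove the following for each invariant ideal $J$; the theorem is the case $J=0$.

\smallskip
\emph{There is $N\geqslant\kappa$ such that $G$ moves every unimodular isotropic $x\in e+I^NM$ into $e+JM$.}
\smallskip

By noetherian induction, assume this for all strictly larger invariant ideals.
If every prime containing $J$ contains $I$, then $J$ contains a power of $I$, and we are done.
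Otherwise, choose $\kp\supseteq J$ with $\kp\not\supseteq I$, and take $s$, $V_0$ and $r$ from Definition~\ref{Def_wide}.

Multiply a basis of $V_0$ by a power of $s$ so that it lies in $V$, and let $L$ be its $A$-span.
Then $M':=L\perp H^r\perp H$ is a free even module inside $M[1/s]$, sharing the last plane with $M$.
For some $c\geqslant 0$,
\[
s^cM\subseteq M'\qquad\text{and}\qquad s^cM'\subseteq M .
\]
Put $t:=s^{2c+\kappa}$.
If $\sigma_{u,m,w}$ is a transvection of $M'$ of level $tA$, then on $M[1/s]$ we have
\[
\sigma_{u,m,w}=\sigma_{s^cu,\ s^{-2c}m,\ s^{-c}w}.
\]
The right side is a transvection of $M$ of level $s^\kappa A\subseteq I^\kappa$.
Thus $G(M',tA)\subseteq G$.

The ideal $J+s^ctA$ is strictly larger than $J$, because $s\notin\kp$.
Let $N$ be its exponent.
Given $x$, we may then assume
\[
x=x'+x'',\qquad x'\in e+s^ctM\subseteq e+tM',\qquad x''\in JM .
\]
Since $x$ is unimodular, $x'$ vanishes nowhere on $\cZ(J)\setminus\cZ(t)$.
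Lemma~\ref{Lem_rel} provides $\gamma\in G$ with $\lambda(\gamma x',f)\equiv1$ modulo $J$.
As $\gamma x''\in JM$, also $\lambda(\gamma x,f)\equiv1$ modulo $J$.
We still have $\gamma x\in e+I^\kappa M$.
So the transvection of Lemma~\ref{Lem_clear} lies in $G$, and it moves $\gamma x$ into $e+JM$.
\end{proof}

The last proof of this section uses the classical link between bilinear maps and immersions of projective spaces.
Lower bounds for $b_2(X)$ from the cup product were studied by Kirk--Livingston \cite{KL}; we need them for $b^+$ and $b^-$ separately.

\begin{proof}[Proof of Proposition \ref{Prop_ample}]
Let $b:=\min(b^+,b^-)$.
The map $\bigwedge^2H^1(X;\R)=H^2(\pi;\R)\to H^2(X;\R)$ is injective.
Therefore
\begin{equation}\label{eqn:chi}
\chi(X)-|\sign X|=2-2n+2b,\qquad \chi(X)\geqslant2-2n+\tbinom n2 .
\end{equation}
So the first ampleness condition says that $2b\geqslant3n$.

Split $H^2(X;\R)$ orthogonally into definite subspaces.
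For independent $x,y\in H^1(X;\R)$, the class $x\smile y$ is nonzero and has square zero.
So both of its projections are nonzero.
We obtain a bilinear map $\beta:\R^n\x\R^n\to\R^b$ that is nonzero on independent pairs.
A tangent vector of $\RP^{n-1}$ is a pair $\pm(x,y)$ with $|x|=1$ and $y\perp x$.
Thus $\beta$ embeds the tangent bundle of $\RP^{n-1}$ in the trivial bundle of rank $b$.

In positive codimension, such a bundle embedding gives an immersion \cite{Hirsch}.
Let $\alpha(m)$ be the number of ones in the binary expansion of $m$.
Davis \cite{Davis} proved that $\RP^{2(m+\alpha(m)-1)}$ does not immerse in $\R^{4m-2\alpha(m)}$.
Hence, whenever $m\geqslant2\alpha(m)$,
\begin{equation}\label{eqn:Davis}
n\geqslant2m+2\alpha(m)-1\quad\Longrightarrow\quad b\geqslant4m-2\alpha(m)+1 .
\end{equation}

Suppose $n\geqslant33$.
Choose a power of two $q\geqslant32$ with $q<n\leqslant2q$.
Then \eqref{eqn:Davis} gives:
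\[
\begin{array}{c|c|c}
m&\text{range of }n&b\text{ is at least}\\ \hline
q/2& q+1\leqslant n\leqslant 5q/4+2&2q-1\\
5q/8& 5q/4+3\leqslant n\leqslant 3q/2+2&5q/2-3\\
3q/4& 3q/2+3\leqslant n\leqslant 7q/4+4&3q-3\\
7q/8& 7q/4+5\leqslant n\leqslant 2q&7q/2-5
\end{array}
\]
In every row $2b\geqslant3n$.
The second ampleness condition follows from \eqref{eqn:chi} for all $n\geqslant10$.

Suppose $5\leqslant n\leqslant32$.
With $m=2,4,6,8,10,12$, we get $b\geqslant7,15,21,31,37,45$ for $n\geqslant5,9,15,17,23,27$, respectively.
So $2(b+6)\geqslant3n$ throughout.
The inequality $\chi(X)+12\geqslant2n+5$ follows from \eqref{eqn:chi} if $n\geqslant6$.
If $n=5$, it follows from $b_2(X)\geqslant2b\geqslant14$.
\end{proof}

\section{Manifolds in a homotopy type with fundamental group $\Z^n$}

Now let $\pi=\Z^n$, with basis $t_1,\dots,t_n$.
The goal of this section is a rigidity theorem that needs neither stabilization nor the classes $u,w$ of Theorem~\ref{Thm_main}.

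\begin{thm}\label{Thm_rigid}
Suppose $X$ is ample, with $\pi_1(X)=\Z^n$.
If $Y$ is homotopy equivalent to $X$ and $\ks(Y)=\ks(X)$, then $Y$ is homeomorphic to $X$.
\end{thm}

\begin{cor}\label{Cor_rigid}
For $n\geqslant33$, two closed orientable topological 4-manifolds with fundamental group $\Z^n$ are homeomorphic if and only if they are homotopy equivalent and have the same Kirby--Siebenmann invariant.\qed
\end{cor}

\begin{rem}
The given homotopy equivalence is usually not homotopic to a homeomorphism.
By Shaneson splitting \cite{Shaneson}, $L_5(A)$ has rank $n+\binom n5+\binom n9+\cdots$, while the subgroup fixing the base point of the structure set has rank at most $n$.
The point of the theorem is that the rest of this group changes the map but not its domain.
\end{rem}

Let $U_k$ be the isometry group of $H^k$.
Let $R_k\subseteq U_k$ be generated by the transvections, flips and scalings of Lemma~\ref{Lem_geom}.
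Since $\mathrm{Wh}(\Z^n)=0$, each $\alpha\in U_k$ represents an element of $L_5(A)$.
By the definition in \cite[\S 6]{Wall}, if that element is zero, then $\alpha\oplus1$ lies in some $R_{k+j}$.

Write $p_i$ for the endomorphism of $A$ that fixes $t_i$ and sends each other $t_j$ to $1$.
It acts on $U_k$ and preserves $R_k$.
Our plan is to approximate $\alpha$ by elements of $R_k$ modulo powers of $I$.
The only possible obstructions come from the elements
\[
\delta_i:=t_i-1+t_i^{-1}.
\]

\begin{lem}\label{Lem_norm}
Suppose $a\in1+I$ and $a\equiv\ol a$ modulo $I^{N+1}$.
Then $a\equiv c\,\ol c\,\prod_i\delta_i^{\varepsilon_i}$ modulo $I^N$, for some $c\in1+I$ and $\varepsilon_i\in\{0,1\}$.
\end{lem}

\begin{proof}
Put $x_i:=t_i-1$, so that $A/I^{N+1}$ is a truncated polynomial ring in the $x_i$.
Modulo $I^3$, we have $\ol x_i\equiv-x_i+x_i^2$ and $\delta_i\equiv1+x_i^2$.
Let $D:=\sum_ix_i^2\,\partial/\partial x_i$.
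For $P$ homogeneous of degree $j$,
\[
\ol P\equiv(-1)^j(P-DP)\pmod{I^{j+2}}.
\]
Modulo two, $D$ is a differential with no homology in positive degrees.
This is clear in one variable, and the general case follows from the K\"unneth formula.

Suppose inductively that $a\equiv1+P+P'$ modulo $I^{j+2}$, where $1\leqslant j<N$ and $P,P'$ are homogeneous of degrees $j,j+1$.
We remove $P$ by dividing $a$, in $A/I^{N+1}$, by factors of the allowed kind.

If $j$ is odd, then $a\equiv\ol a$ forces $P=0$.
If $j$ is even, it forces $DP=-2P'$.
So $P=DQ+2Q'$, with $Q,Q'$ homogeneous of degrees $j-1,j$.
If $j\geqslant4$, then $c:=1+Q+Q'$ has $c\ol c\equiv1+P$ modulo $I^{j+1}$.
If $j=2$, we may take $Q=\sum_i\varepsilon_ix_i$ with $\varepsilon_i\in\{0,1\}$.
Then $c:=1+Q'$ has $c\ol c\prod_i\delta_i^{\varepsilon_i}\equiv1+P$ modulo $I^3$.
\end{proof}

\begin{lem}\label{Lem_approx}
Let $k\geqslant2$, and suppose $\alpha\in U_k$ has $p_i(\alpha)\in R_k$ for all $i$.
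Then for each $N$ there is $\rho\in R_k$ with $\rho\alpha\equiv1$ modulo $I^N$.
\end{lem}

\begin{proof}
First work modulo $I^{N+1}$.
For $j=k,\dots,2$ in turn, we multiply $\alpha$ on the left by elements of $R_k$ so that it fixes $e_j$ and $f_j$.
By orthogonality to the planes already treated, $\alpha e_j$ and $\alpha f_j$ lie in $H^j+I^{N+1}H^k$.
Apply Lemma~\ref{Lem_aug} in $H^j$ to the component of $\alpha e_j$, and then Lemma~\ref{Lem_clear} in $H^k$, to get $\alpha e_j\equiv e_j$.
Then $\lambda(\alpha f_j,e_j)\equiv1$.
Lemma~\ref{Lem_clear} with $e$ and $f$ exchanged gives $\alpha f_j\equiv f_j$.
Modulo $I^{N+1}$, these transvections fix the planes already treated.

Now $\alpha e_1\equiv ae_1+bf_1$.
After a flip and a sign, $a\in1+I$, so $a$ is invertible modulo $I^{N+1}$.
Apply Lemma~\ref{Lem_clear} to suitable multiples of $\alpha e_1$ and $\alpha f_1$.
We obtain
\[
\alpha\equiv\Delta_1(a),\qquad\text{where}\quad \Delta_j(a):\ e_j\mapsto ae_j,\quad f_j\mapsto\ol a^{\,-1}f_j .
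\]
Since $I/I^2\cong\pi$, a scaling arranges that $a\in1+I^2$.
The determinant of $\alpha$ is a unit $\pm g$ of $A$, and it is congruent to $a/\ol a\in1+I^2$.
So it equals $1$, and $a\equiv\ol a$.

From here on work modulo $I^N$, and let $\ol R$ be the image of $R_k$.
Factor $a$ as in Lemma~\ref{Lem_norm}.
By Whitehead's lemma, $\mathrm{diag}(c,c^{-1})$ is a product of elementary matrices.
Their hyperbolic extensions lift to transvections, so $\Delta_1(c)\Delta_2(c^{-1})\in\ol R$.
Its commutator with the first flip is $\Delta_1(c\ol c)$.
Therefore
\[
\alpha\in\ol R\cdot\prod_j\Delta_1(\delta_j)^{\varepsilon_j}.
\]
Apply $p_i$, which fixes $\delta_i$ and sends each other $\delta_j$ to $1$.
The hypothesis shows that $\Delta_1(\delta_i)^{\varepsilon_i}\in\ol R$ for each $i$.
So $\alpha\in\ol R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_rigid}]
We first remove the normal invariant of a homotopy equivalence $h:Y\to X$.
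This step is standard; see \cite[\S 16]{Wall} and \cite{KT}.

The normal invariant lies in $[X,G/\mathrm{TOP}]\cong\Z\oplus H^2(X;\Z/2)$.
Its first coordinate is a difference of signatures, so it vanishes.
Call the second coordinate $\xi$.
For $y,z\in H^1(X;\Z)$, the number $\langle\xi yz,[X]\rangle$ is a codimension-two Arf invariant of $h$.
By Shaneson splitting, it is determined by the surgery obstruction of $h$, so it is zero.
Thus the Poincar\'e dual of $\xi$ dies in $H_2(\Z^n;\Z/2)$, and so it is represented by some $x\in\pi_2(X)$.
By \cite{KT},
\[
w_2(x)=\langle\xi^2,[X]\rangle=\ks(Y)-\ks(X)=0 .
\]
The pinch map $X\to X\vee S^4\to X$ defined by $x\circ\eta^2$ is a homotopy equivalence with normal invariant $(1+w_2(x))\,\xi$ \cite{CH,KT}.
After composing $h$ with its inverse, we may assume that $h$ is normally bordant to the identity.

By the surgery exact sequence \cite[11.3A]{FQ}, $(Y,h)$ results from acting on $(X,\mathrm{id})$ by some $\theta\in L_5(A)$.
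The group $L_5(\Z[t_i^{\pm1}])$ is generated by the obstruction of $S^1\x E_8\to S^1\x S^4$.
It acts trivially, as one sees by summing $X\x[0,1]$ with $S^1\x E_8$ along a circle.
Since $L_5(\Z)=0$, replacing $\theta$ by $\theta-\sum_ip_i(\theta)$ gives $p_i(\theta)=0$ for all $i$.

Represent $\theta$ by $\alpha\in U_k$, with $k\geqslant2$ so large that $p_i(\alpha)\in R_k$ for all $i$.
By the construction of the action, $Y$ is obtained from $X_k$ by surgery on disjoint framed spheres, with geometric duals, representing $\alpha e_1,\dots,\alpha e_k$.

Put $M_j:=K(X)\perp H^j$ and $N_0:=1$.
For $1\leqslant j\leqslant k$, the module $M_{j-1}$ is locally wide by Lemma~\ref{Lem_wide}.
Let $N_j$ be the exponent given by Theorem~\ref{Thm_alg} for $M_j=M_{j-1}\perp H$ and $\kappa=N_{j-1}$.
Lemma~\ref{Lem_approx} supplies $\rho\in R_k$ such that the hyperbolic pairs $(x_i,y_i):=(\rho\alpha e_i,\rho\alpha f_i)$ are congruent to $(e_i,f_i)$ modulo $I^{N_k}$.

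We make these pairs standard, by downward induction on $j$.
Suppose that they are standard for $i>j$, and that for $i\leqslant j$ they lie in $M_j$ and are standard modulo $I^{N_j}$.
Theorem~\ref{Thm_alg} moves $x_j$ to $e_j$.
Then Lemma~\ref{Lem_clear}, with $J=0$ and with $e$ and $f$ exchanged, moves $y_j$ to $f_j$ and fixes $e_j$.
Both isometries lie in $G(M_j,I^{N_{j-1}})$.
So the remaining pairs are standard modulo $I^{N_{j-1}}$, and by orthogonality they lie in $M_{j-1}$.

We have carried each $\alpha e_i$ to $e_i$ by a product of transvections, flips and scalings.
By Lemmas~\ref{Lem_geom} and~\ref{Lem_scob}, $Y$ is homeomorphic to $X$.
\end{proof}

\end{document}
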